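\documentclass[]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\spe}{sp}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathbb B}
\newcommand{\calA}{\mathcal A}
\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\calK}{\mathcal K}
\newcommand{\calL}{\mathcal L}
\newcommand{\calM}{\mathcal M}
\newcommand{\calN}{\mathcal N}
\newcommand{\calO}{\mathcal O}
\newcommand{\calP}{\mathcal P}
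\newcommand{\calT}{\mathcal T}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\HT}{\pi_{\mathrm{HT}}}
\newcommand{\rat}{\mathrm{rat}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Fundamental groups of $p$-rank strata]{Fundamental groups of the $p$-rank strata of the Siegel moduli spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Yu, the $p$-adic monodromy of the $p$-rank $f$ stratum of a Siegel moduli space of genus $g$ maps onto $\GL_f(\Z_p)$. We determine its kernel when $g\ge 3$ and $f\le g-2$: the \'etale fundamental group of the stratum is the product of $\GL_f(\Z_p)$ and the prime-to-$p$ congruence group. For every other pair $(g,f)$ this description is false. We also compute the fundamental groups of the closed strata and of the strata with Iwahori level structure.
\end{abstract}

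\maketitle

\section{Introduction}\label{sec:1}

This paper builds on the work of Yu \cite{yu}, who computed the image of the $p$-adic monodromy on every $p$-rank stratum of a Siegel moduli space. Our aim is to compute the kernel, and with it the whole \'etale fundamental group of the stratum.

Fix a prime $p$ and put $k=\overline{\F}_p$. Fix also an integer $N\ge 3$ prime to $p$ and a compatible system of roots of unity. We write $\calA_{g,1,N}$ for the moduli scheme of principally polarized abelian varieties of dimension $g$ with a symplectic level-$N$ structure, and $\calA=\calA_{g,1,N}\otimes k$. For $0\le f\le g$, let $\calA^f$ (resp.\ $\calA^{\le f}$) be the reduced subscheme of $\calA$ on which the $p$-rank equals $f$ (resp.\ is at most $f$). Put
\[ K(N)=\ker\Big(\prod_{\ell\ne p}\Sp_{2g}(\Z_\ell)\to \Sp_{2g}(\Z/N\Z)\Big). \]
The \'etale quotient of the universal $p$-divisible group and the prime-to-$p$ Tate module define homomorphisms
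\[ \rho^f:\pi_1(\calA^f,\bar x)\to \GL_f(\Z_p),\qquad \rho^{(p)}:\pi_1(\calA^f,\bar x)\to K(N). \]
The main theorem of \cite{yu} says that $\rho^f$ is surjective. Our main result is the following.

\begin{thm}\label{main}
The homomorphism
\[ (\rho^f,\rho^{(p)}):\pi_1(\calA^f,\bar x)\to \GL_f(\Z_p)\times K(N) \]
is an isomorphism if and only if $g\ge 3$ and $f\le g-2$.
\end{thm}

In this range, therefore, every connected finite \'etale cover of $\calA^f$ is dominated by a member of the Igusa tower at some prime-to-$p$ level. No tameness or equivariance is required of the cover, and $p=2$ is allowed.

The surjectivity of $\rho^g$ is due to Igusa for $g=1$, and to Faltings and Chai \cite{fc} and Ekedahl \cite{ekedahl} in general. The prime-to-$p$ monodromy of Hecke-invariant subvarieties was determined by Chai \cite{chai}. Chai and Oort \cite{co} proved that the $p$-adic monodromy is maximal on every non-supersingular central leaf. The components of Igusa varieties of Hodge type were then studied by van Hoften and Xiao \cite{vhx} and by Kret and Shin \cite{ks}. For local monodromy, see Lau \cite{lau} and Bhatnagar \cite{bhatnagar}. All of these results concern the image of a monodromy representation. The new assertion in Theorem~\ref{main} is the injectivity; our argument also reproves the surjectivity in the stated range.

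The same method applies to the closed strata, among them $\calA$ itself.

\begin{thm}\label{closed}
For $g\ge 3$ and $0\le f\le g$, the prime-to-$p$ monodromy is an isomorphism $\pi_1(\calA^{\le f},\bar x)\simeq K(N)$.
\end{thm}

Let $\calA^f_{\Gamma_0(p)}$ be the $p$-rank $f$ stratum of the moduli space with Iwahori level structure. Its connected components are determined in \cite[Theorem 5.3]{yu}. In Section~\ref{sec:8} we deduce

\begin{thm}\label{iwahori}
For $g\ge 3$ and $f\le g-2$, the fundamental group of each connected component of $\calA^f_{\Gamma_0(p)}$ is $I_f\times K(N)$, where $I_f$ is an Iwahori subgroup of $\GL_f(\Z_p)$.
\end{thm}

The proof goes through characteristic zero. A cover of $\calA^f$ lifts to the tube of $\calA^f$. At infinite level this tube is the preimage, under Scholze's Hodge--Tate period map, of a subset of the Lagrangian Grassmannian. We continue the cover analytically to the whole moduli space and apply the congruence subgroup theorem \cite{bms}. The continuation theorems are proved in Sections~\ref{sec:2}--\ref{sec:4}, and the passage to the tube is explained in Section~\ref{sec:5}. The set across which the cover must be continued has codimension $g-f$. Section~\ref{sec:6} treats codimension at least three and shows that the range in Theorem~\ref{main} is sharp. Codimension two needs a further argument, given in Section~\ref{sec:7}.

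Several ideas come from earlier work. Section~\ref{sec:2} follows Grothendieck's algebraization method \cite{sga2}; rigid extension theorems of this kind go back to Bartenwerfer and L\"utkebohmert, see \cite{lut}. The approximation of the period map at finite level is due to Scholze \cite{torsion}, and its finiteness on formal models is used in \cite{ps,cs}. Enlarging a domain by a contracting Hecke operator is also a device of \cite{torsion}. Lemma~\ref{frob} rests on the known relation between Frobenius and Hecke operators on Igusa varieties \cite{mantovan}.

\section{Extension of covers of affinoid spaces}\label{sec:2}

\subsection{}
Let $C=\mathbb C_p$. Rigid spaces over $C$ are regarded as adic spaces, and $\B^n$ is the closed unit polydisc. A \emph{cover} always means a finite \'etale morphism. If $E$ is a normal rigid space of pure dimension $n$, a \emph{branched cover} of $E$ is a finite morphism $V\to E$ with $V$ normal of pure dimension $n$.

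For a reduced affinoid $E$, let $\spe:E\to \wt E$ be the map onto its canonical reduction. If $E$ has pure dimension $n$, so does $\wt E$. A morphism of affinoids is finite if and only if its reduction is finite \cite[6.3.5]{bgr}.

We use three properties of the ring $R=\calO_C\langle z_1,\dots,z_n\rangle$. It is coherent, and the $p$-power torsion of a finitely generated $R$-module is killed by a single power of $p$ \cite[\S1]{bl}. It is also almost noetherian. In particular, every submodule $J$ of a finitely generated $R$-module has a finitely generated submodule containing $pJ$ (\cite[Satz 5.1]{kiehl}, \cite[\S2.11]{zavyalov}).

\begin{lm}\label{bundle}
Let $n\ge 3$ and $U=\bigcup_{i=1}^3\{|z_i|=1\}\subset \B^n$. Every vector bundle $\calE$ on $U$ is the restriction of the kernel of a map of finite free modules on $\B^n$.
\end{lm}

\begin{proof}
It suffices to show that every vector bundle on $U$ is generated by finitely many global sections. Indeed, $\calE^\vee$ then has a finite free presentation, which we dualize, and $\calO(U)=\calO(\B^n)$.

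Let $\mathfrak U\subset \Spf R$ be the open formal subscheme with generic fiber $U$. We compute cohomology using its three standard affine opens. For each $j$ the scheme $\mathfrak U\otimes \calO_C/p^j$ is quasi-affine, and
\[ H^0(\mathfrak U,\calO/p^j)=R/p^j,\qquad H^1(\mathfrak U,\calO/p^j)=0. \]
Choose a coherent model $\calN$ of $\calE^\vee$ on $\mathfrak U$ \cite[\S5]{bl}. Put $\calM=\calN^\vee$ and $H=H^1(\mathfrak U,\calM)$. The sheaf $\mathcal{E}xt^1(\calN,\calO)$ vanishes after inverting $p$, so it is killed by some $p^c$. Put $j=c+2$ and $\calK=\mathcal{H}om(\calN,\calO/p^j)$. Then $\calM/p^j\to \calK$ is injective, with cokernel killed by $p^c$. Hence $p^c$ kills the kernel of $H/p^jH\to H^1(\calK)$.

By quasi-affineness $\calN/p^j$ has a finite free presentation. So $\calK$ is the kernel of a map $(\calO/p^j)^a\to(\calO/p^j)^b$, and $H^1(\calK)$ embeds in the cokernel of $(R/p^j)^a\to (R/p^j)^b$. Apply the almost noetherian property to the image of $H$ in $H^1(\calK)$. We obtain a finitely generated submodule $H_0\subset H$ such that
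\[ p^{c+1}H\subset H_0+p^{c+2}H. \]
Iterating this inclusion on \v Cech cochains, which are $p$-adically complete, gives $p^{c+1}H\subset H_0$. Thus the $p$-power torsion of $H$ is killed by some $p^e$.

A section of $\calM/p^{e+1}$ has a lifting obstruction in $H[p^{e+1}]$. The obstruction to lifting its reduction modulo $p$ is $p^e$ times that class, so it vanishes. As $\calM/p^{e+1}$ is globally generated, finitely many sections of $\calM$ generate $\calM/p$. By Nakayama's lemma they generate $\calM$.
\end{proof}

\begin{lm}\label{kugel}
Let $E$ be a normal affinoid of pure dimension $n$, let $Z\subset \wt E$ be closed, and put $E'=E\setminus \spe^{-1}(Z)$.
\begin{enumerate}
\item Every closed analytic subset of $E$ of dimension greater than $\dim Z$ meets $E'$.
\item If $\dim Z\le n-2$, then $\calO(V)=\calO(V|_{E'})$ for every branched cover $V$ of $E$. In particular, restriction of branched covers to $E'$ is fully faithful.
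\item If $\dim Z\le n-3$ and $E'$ is smooth, then every cover of $E'$ extends to a branched cover of $E$.
\end{enumerate}
\end{lm}

\begin{proof}
(1) If $F\subset E$ is closed and reduced, then $\wt F\to \wt E$ is finite and $\dim \wt F=\dim F$.

Put $c=2$ for (2) and $c=3$ for (3). By lifting a Noether normalization of $\wt E$ adapted to $Z$, we find a finite map $E\to \B^n$ whose reduction sends $Z$ into $\{z_1=\dots=z_c=0\}$. Let $E''\subset E'$ be the preimage of $U=\bigcup_{i\le c}\{|z_i|=1\}$.

(2) We may replace $E$ by $V$. As $E$ is normal, $\calO(E)$ is a reflexive $\calO(\B^n)$-module, hence the kernel of a map of finite free modules. Since $\calO(\B^n)=\calO(U)$, we get $\calO(E)=\calO(E'')$. The map $\calO(E')\to\calO(E'')$ is injective, because $\spe(E'')$ is dense in $\wt E$.

(3) Let $V'$ be a cover of $E'$ and $V''=V'|_{E''}$. The finite map $V''\to U$ is flat, as both spaces are smooth of dimension $n$. By Lemma~\ref{bundle}, the $\calO(E)$-algebra $\calO(V'')$ is a finite reflexive $\calO(\B^n)$-module, and it defines a finite map $V\to E$ with $V|_{E''}=V''$. The image in $\B^n$ of the singular locus of $V$ misses $U$, so it has dimension at most $n-3$ by (1). Hence $V$ is normal by Serre's criterion. Applying (2) to the preimages of the principal affine opens in $\wt E\setminus Z$ gives $V|_{E'}=V'$.
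\end{proof}

\section{The Hodge--Tate period map}\label{sec:3}

\subsection{}\label{sec:31}
From now on $g\ge 3$, except in Subsection~\ref{sec:63}, and $n=g(g+1)/2$. Let $\Lambda=\Z_p^{2g}$ have the symplectic basis $e_1,\dots,e_g,e_1',\dots,e_g'$. Put $G=\Sp(\Lambda)$ and $\Gamma_m=\ker(G(\Z_p)\to G(\Z/p^m))$. A direct summand of $\Lambda$ and its scalar extensions are denoted by the same letter.

Let $\Fl$ be the Lagrangian Grassmannian of $\Lambda$, as a rigid space over $C$, with special fiber $\Fl_k$. Each of the $2^g$ coordinate Lagrangians is the center of a big cell, consisting of the graphs of symmetric matrices. The unit polydiscs of these cells cover $\Fl$. We call them \emph{charts}.

Let $X_m$ be the rigid space attached to the minimal compactification of $\calA_{g,1,Np^m}\otimes C$. It is normal, proper and connected. The locus $X_m^\circ$ of good reduction is a smooth quasi-compact open subset. We recall the following facts from \cite[Section 3.3, especially Proposition 3.3.1 and Theorem 3.3.18]{torsion}.
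\begin{itemize}
\item[(a)] There is a perfectoid space $X_\infty\sim\varprojlim X_m$ with an action of $G(\Q_p)$ preserving the good reduction locus $X_\infty^\circ$. There is an equivariant map $\HT:X_\infty\to \Fl$, compatible with change of $N$.
\item[(b)] For a chart $D$, the set $\HT^{-1}(D)$ is affinoid. For large $m$ it is the preimage of an affinoid $D_m\subset X_m$, and $\bigcup_m\calO^+(D_m)$ is dense in $\calO^+(\HT^{-1}(D))$.
\item[(c)] Let $x$ be given by an abelian variety $A$ over a complete algebraically closed field $C'\supset C$, with $T_pA=\Lambda$. Then $\HT(x)$ is the Hodge--Tate subspace $L=\Lie A\subset\Lambda\otimes C'$. If $0\to T\to \wt A\to A'\to 0$ is the Raynaud extension of $A$, then $L$ is the preimage in $T_p\wt A\otimes C'$ of the Hodge--Tate subspace of $A'$.
\end{itemize}
In (c), if $A$ has bad reduction, then $L\cap\Lambda\supset T_pT\ne 0$. If $A$ has good reduction, then
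\begin{equation}\label{eq:mult}
L\cap\Lambda=T_p\big(A[p^\infty]^{\rm mul}\big).
\end{equation}
Indeed, an element of $T_pA$ is a homomorphism $A^t[p^\infty]\to\mu_{p^\infty}$. It lies in $L$ exactly when its differential is zero, that is, when it kills the connected part. So the $p$-rank of the reduction is the rank of $L\cap\Lambda$.

\subsection{}\label{sec:32}
For an open subset $U$ of a closed subvariety of $\Fl$, we define the diamond
\[ X[U]=X^\circ_\infty\times_{\Fl}U. \]
If $U\subset \Fl$ is quasi-compact open, then $\HT^{-1}(U)$ is the preimage of a quasi-compact open $U_m\subset X_m$ for large $m$. Putting $U_m^\circ=U_m\cap X_m^\circ$, we have $X[U]=\varprojlim U_m^\circ$. Likewise, if $U$ is the intersection of a decreasing sequence of quasi-compact opens $U^j\subset\Fl$, then $X[U]=\varprojlim X[U^j]$.

For such limits, the category of covers is the colimit of the categories of covers at the finite stages. The same holds for the open and closed subsets of a cover \cite[11.22, 11.23, 15.6]{diamonds}.

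\begin{lm}\label{approx}
Let $D$ be a chart and $b\ge 1$. For all large $m$ there is a finite morphism $\varphi_m:D_m\to D$ whose coordinates are congruent to those of $\HT$ modulo $p^b$. If finitely many quasi-compact opens $U\subset D$ are given and $b$ is large, then $U_m=\varphi_m^{-1}(U)$ for each of them.
\end{lm}

\begin{proof}
By (b) we can choose $z_1',\dots,z_n'\in\calO^+(D_m)$ congruent to the coordinates of $\HT$. They define $\varphi_m$. The last assertion holds because rational subsets do not change under small perturbations of their equations.

Put $R=\calO(D_m)$, and let $R'$ be the integral closure of $\calO_C[z_1',\dots,z_n']+R^{\circ\circ}$ in $R$. A point of $\Spa(R,R')$ is represented by a map $(R,R')\to(C',C'^+)$ with $C'$ complete and algebraically closed. Lift the underlying $(C',\calO_{C'})$-point of $D_m$ to $X_\infty$. Since every $X_{m'}$ is proper, the lift extends to a $(C',C'^+)$-point of $X_\infty$. Its image under $\HT$ has coordinates in $C'^+$, so it lies in $D$. The point therefore lies over $D_m$, which means that $R^\circ$ maps into $C'^+$.

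It follows that $R'=R^\circ$. Thus the reduction of $\varphi_m$ is finite, and so is $\varphi_m$.
\end{proof}

The next lemma allows us to ignore the locus of bad reduction.

\begin{lm}\label{boundary}
Let $U$ be a quasi-compact open subset of a chart. For all large $m$, every cover of $U_m^\circ$ extends to a branched cover of $U_m$, and $\calO(V)=\calO(V|_{U_m^\circ})$ for every branched cover $V$ of $U_m$.
\end{lm}

\begin{proof}
By gluing we may assume that $U$ is a rational subset $\{|h_i|\le|h_0|\ne 0\}$. Choose $\varphi_m$ as in Lemma~\ref{approx}. We take $b$ so large that $U_m=\varphi_m^{-1}(U)$, and that the pull-backs by $\varphi_m$ and $\HT$ of the coordinates $z_i$ and of the $h_i/h_0$ agree modulo $p$.

Let $\mathfrak D$ be an affine open in the $p$-adic completion of the minimal compactification of $\calA_{g,1,N}\otimes\calO_C$. Let $E\subset U_m$ be the preimage of its generic fiber $\mathfrak D_C$. The functions $z_i$ and $h_i/h_0$, together with topological generators of $\calO(\mathfrak D)$, give a closed embedding $U\times\mathfrak D_C\subset\B^s$. The map $E\to\B^s$ is finite because $\varphi_m$ is finite. So $E$ is affinoid and $\wt E\to\mathbb A^s_k$ is finite. We have $E\cap X_m^\circ=E\setminus\spe^{-1}(Z)$, where $Z\subset\wt E$ is the preimage of the boundary. By Lemma~\ref{kugel} and gluing, it is enough to prove that $\dim Z\le n-g$.

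Let $\xi$ be a generic point of $Z$. Formal fibers are open and the boundary of $X_m$ is nowhere dense. Hence, over a suitable complete algebraically closed field $C'$, the point $\xi$ is the specialization of a $C'$-point of $E$ outside the boundary. Lift this point to $x\in X_\infty$. It is given by an abelian variety with bad reduction, whose abelian part $A'$ has dimension less than $g$. The moduli space containing $A'$ has dimension at most $n-g$. So $A'$ is defined over a complete algebraically closed field $C''$, with $C\subset C''\subset C'$, whose residue field $k''$ has transcendence degree at most $n-g$ over $k$.

By (c), $\HT(x)$ is defined over $C''$. The specialization of $x$ in the minimal compactification lies over the moduli point of the special fiber of $A'$ \cite[V.2]{fc}, so it is defined over $k''$. Thus the image of $\xi$ in $\mathbb A^s$ has coordinates in $k''$. Since $\wt E\to\mathbb A^s_k$ is finite, the bound follows.
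\end{proof}

\section{Covers over open subsets of the flag variety}\label{sec:4}

\subsection{}\label{sec:41}
Let $0\le r\le g-2$; we shall need $r=0$ and $r=f$. Write
\[ \Lambda=W\oplus M\oplus W',\qquad W=\langle e_1,\dots,e_r\rangle,\quad W'=\langle e_1',\dots,e_r'\rangle, \]
where $M$ is spanned by the remaining basis vectors. Let $S\subset\Fl$ be the subvariety of Lagrangians containing $W$, and put $d=\dim S$. It is the Lagrangian Grassmannian of $M$, and $S=\Fl$ when $r=0$.

On a big cell whose center contains $W$, write the symmetric matrix in blocks $(z_{11},z_{12},z_{22})$, where $z_{11}$ is the $r\times r$ block belonging to $W$. Then $S$ is given by $z_{11}=z_{12}=0$. The resulting polydiscs $\B^d$ are the charts of $S$. For a closed subset $Z\subset\Fl_k$ we put
\[ S_Z=S\setminus\spe^{-1}(Z). \]

If $V$ is a cover of $X[U]$ and $U'\subset U$ is open, let $\calF_V(U')$ be the set of open and closed subsets of $V|_{X[U']}$. This defines a sheaf on $U$.

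\begin{lm}\label{transfer}
Let $U$ be a rational subset of a chart of $S$, let $U'\subset U$ be quasi-compact open, and let $V$ be a cover of $X[U]$. If $\calO(U)\to\calO(U')$ is injective (resp.\ bijective), then so is $\calF_V(U)\to\calF_V(U')$.
\end{lm}

\begin{proof}
Let $U^j\subset\Fl$ be the product of $U$ and the polydisc on which the entries of $z_{11}$ and $z_{12}$ have absolute value at most $|p|^j$. Define $U'^j$ in the same way. The map $\calO(U^j)\to\calO(U'^j)$ is injective (resp.\ bijective, by the open mapping theorem).

The cover $V$ comes from compatible covers $V_{j,m}$ of $(U^j)^\circ_m$, for $j$ large and $m$ large in terms of $j$. The set $\calF_V(U)$ is the colimit of the sets of idempotents of $\calO(V_{j,m})$. The set $\calF_V(U')$ is obtained in the same way from the restrictions $V'_{j,m}$ to $(U'^j)^\circ_m$.

Fix $j$ and take $m$ large. By Lemma~\ref{boundary}, $V_{j,m}$ extends to a branched cover of $(U^j)_m$. Through $\varphi_m$ this is a branched cover of $U^j$. Let $\calE$ be the direct image of its structure sheaf. Lemmas~\ref{approx} and~\ref{boundary} give
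\[ \calO(V_{j,m})=\calE(U^j),\qquad \calO(V'_{j,m})=\calE(U'^j). \]
As $\calE$ is reflexive, it is the kernel of a map of finite free modules on $U^j$. So $\calE(U^j)\to\calE(U'^j)$ is injective (resp.\ bijective).
\end{proof}

\subsection{}
We call a closed subset of the adic space $S$ \emph{thin} if it is a union, possibly infinite, of algebraic subvarieties of codimension at least two defined over $\Q_p$. The group $G(\Z_p)$ acts continuously on the topological space $\Fl$. So the translates of one such subvariety by a compact subgroup preserving $S$ form a thin set.

\begin{prop}\label{hartogs}
Let $Z\subset S_k$ be closed of codimension at least two. Let $\Theta\supset S_Z$ be either
\begin{itemize}
\item[(i)] $S_{Z'}$, for a closed subset $Z'\subset Z$, or
\item[(ii)] $S\setminus B$, for a thin subset $B\subset\spe^{-1}(Z)$.
\end{itemize}
Then $\calF_V(\Theta)=\calF_V(S_Z)$ for every cover $V$ of $X[\Theta]$. Consequently, restriction of covers from $X[\Theta]$ to $X[S_Z]$ is fully faithful.
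\end{prop}

\begin{proof}
The last statement follows from the first. Indeed, a morphism $V_1\to V_2$ is an open and closed subset of $V_1\times V_2$ of degree one over $V_1$, and the degree is a locally constant function on $V_1$.

In case (i), cover $\Theta$ by affinoids of the form $\{|\psi|=1\}$ in charts, with $\psi$ an integral polynomial, and apply Lemmas~\ref{kugel}(2) and~\ref{transfer}.

We turn to (ii). Call a nonempty subset of a polydisc \emph{standard} if it is given by finitely many inequalities $|\psi_i|\ge\epsilon_i$, with polynomials $\psi_i$ and $\epsilon_i\in|C^\times|$. A standard set contains the Gauss point and is connected. Indeed, each of its $C$-points is joined to the Gauss point by the path of Gauss points of polydiscs of growing radius, and no $|\psi_i|$ decreases along this path. The intersection of two standard sets, possibly in different charts, is standard in either chart.

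We claim that each $x\in\Theta$ has a standard neighborhood $U_x\subset\Theta$, with a quasi-compact open $U_x'\subset U_x\cap S_Z$ containing the Gauss point, such that $\calO(U_x)=\calO(U'_x)$.

Work in a chart $\B^d\subset\mathbb A^d$ containing $x$. Choose a nonconstant polynomial $\bar u$ vanishing on $Z\cap\mathbb A^d_k$, and a vector $\bar v\in k^d$ at which the top homogeneous part of $\bar u$ is nonzero. The field $C$ has infinite transcendence degree over $\Q_p$. So $\bar v$ lifts to a vector $v\in\calO_C^d$ whose entries are algebraically independent over the field $\Q_p(x)$ generated by the coordinates of $x$. Choose integral linear coordinates $(y',y)$ on $\B^{d-1}\times\B^1$ for which $v$ is the last basis vector.

Let $B_0$ be one of the subvarieties making up $B$. The directions of the lines through $x$ that meet the projective closure of $B_0\cap\mathbb A^d$ form a proper closed subset of $\mathbb P^{d-1}$ defined over $\Q_p(x)$. It does not contain $v$. Hence the image of $B_0\cap\mathbb A^d$ under $y'$ is closed and does not contain $y'(x)$. For each $b\in B\cap\B^d$ we thus have a polynomial $\psi_b(y')$ and a number $\epsilon_b\in|C^\times|$ with $\psi_b(b)=0$ and $|\psi_b(x)|\ge\epsilon_b$. As $B\cap\B^d$ is quasi-compact, it is covered by finitely many of the open sets $\{|\psi_b|\le|p|\epsilon_b\}$. The corresponding inequalities $|\psi_b|\ge\epsilon_b$ define a standard set $\Delta\subset\B^{d-1}$. The set $U_x=\Delta\times\B^1$ contains $x$ and misses $B$.

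After scaling, $\bar u$ lifts to an integral polynomial $u$ which is monic in $y$. Since $\dim Z\le d-2$, there is an integral polynomial $\psi(y')$ whose reduction is nonzero and vanishes on $Z\cap\mathbb A_k^d$. Put
\[ U_x'=U_x\cap\big(\{|u|=1\}\cup\{|\psi|=1\}\big)\subset S_Z. \]
A function on $U_x\cap\{|u|=1\}$ has a unique expansion $\sum_{j\in\Z}c_ju^j$, where $c_j\in\calO(\Delta)[y]$ has degree less than $\deg_y u$. If the function extends to $U'_x$, then the $c_j$ with $j<0$ vanish over $\Delta\cap\{|\psi|=1\}$. They vanish identically, because $\Delta$ is smooth and connected. This proves the claim.

Now let $s\in\calF_V(S_Z)$. By Lemma~\ref{transfer}, its restriction to $U_x'$ extends to some $s_x\in\calF_V(U_x)$. The same lemma shows that a section of $\calF_V$ on a standard set is determined by its germ at the Gauss point. So the $s_x$ agree on overlaps and glue to a section on $\Theta$. Both $S_Z$ and $\Theta$ are unions of standard sets. Hence this section extends $s$, and it is the only one that does.
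\end{proof}

\subsection{}
A cover of $X[U]$ is called \emph{congruence} if it becomes constant when $N$ is replaced by some multiple prime to $p$. Let $Z_\rat\subset\Fl_k$ be the set of Lagrangians containing a nonzero $\F_p$-rational vector. It is closed of codimension $g\ge 3$.

\begin{prop}\label{purity}
Let $Z\subset\Fl_k$ be closed.
\begin{enumerate}
\item If $Z$ has codimension at least two, then $X[\Fl_Z]$ is nonempty and connected.
\item If $Z$ has codimension at least three, then every cover of $X[\Fl_Z]$ is congruence.
\end{enumerate}
\end{prop}

\begin{proof}
(1) As $X_m$ is connected, so is $X_m^\circ$ for large $m$, by Lemma~\ref{boundary}. Hence $X[\Fl]$ is connected, and we apply Proposition~\ref{hartogs}(i).

(2) By Proposition~\ref{hartogs}(i) we may enlarge $Z$ so that it contains $Z_\rat$. Put $U=\Fl_Z$. Then $U_m=U_m^\circ$. For otherwise $U_m$ would contain a formal fiber of bad reduction, and hence an abelian variety over $C$ with bad reduction. Its Hodge--Tate subspace would contain a primitive vector of $\Lambda$, which is impossible on $U$.

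The given cover comes from a cover $V$ of $U_m$ with $m$ large. For each chart $D$, Lemma~\ref{approx} shows that $U_m\cap D_m$ is the complement of the preimage of a closed subset of $\wt D_m$ of dimension at most $n-3$. By Lemma~\ref{kugel}(2) and (3), $V$ extends to a branched cover of $X_m$. This extension is algebraic by GAGA.

By Zariski--Nagata purity, its branch locus in $\calA_{g,1,Np^m}\otimes C$ is a divisor or is empty. The closure of this locus misses $U_m$, so it is empty by Lemma~\ref{kugel}(1). We have obtained an algebraic cover of $\calA_{g,1,Np^m}\otimes C$. Every subgroup of finite index in $\Sp_{2g}(\Z)$ contains a principal congruence subgroup \cite{bms}. By the Riemann existence theorem, the cover becomes constant on some $\calA_{g,1,N'p^{m'}}\otimes C$.
\end{proof}

\section{From a stratum to its tube}\label{sec:5}

\subsection{}\label{sec:51}
Let $\calZ\subset\calA$ be a reduced locally closed subscheme. Its \emph{tube} $\calT$ is the sub-v-sheaf of $X_0^\circ$ formed by the maps $\Spa(R,R^+)\to X_0^\circ$ under which every rank one point specializes into $\calZ$.

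Consider such a map, with $\Spa(R,R^+)$ a totally disconnected perfectoid space. It comes from an $R^+$-point of $\calA_{g,1,N}$. We claim that the induced point with values in $\wt R=R^\circ/R^{\circ\circ}$ lies in $\calZ$. Since open coverings of $\Spa(R,R^+)$ split, we may work in an affine open where $\calZ=V(u_1,\dots,u_a)\setminus V(h_1,\dots,h_b)$, and assume that $|h_1|\ge|h_i|$ for all $i$. At all rank one points we have $|u_i|<1$ and $|h_1|=1$. By compactness of the Berkovich spectrum, $u_i\in R^{\circ\circ}$ and $h_1\in(R^\circ)^\times$, which proves the claim. The same compactness shows that the map $\Spec\wt R\to\calZ$ is determined by its values at the rank one points.

Let $Y$ be a cover of $\calZ$. Pull it back to $\wt R$, lift it along the henselian pair $(R^\circ,R^{\circ\circ})$, and invert $p$. This is functorial in $R$. Covers satisfy v-descent \cite[9.7]{diamonds}, so we obtain a cover $V_Y$ of $\calT$. By construction, $V_Y$ is constant on the open residue polydisc of each point of $\calZ(k)$.

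\begin{lm}\label{faithful}
The functor $Y\mapsto V_Y$ is fully faithful.
\end{lm}

\begin{proof}
The functor preserves products and degrees. So it suffices to show that every open and closed subset $V'\subset V_Y$ comes from one of $Y$.

Each $y\in Y(k)$ gives a lift $\Delta_y\to V_Y$ of a residue polydisc, and every $C$-point of $V_Y$ lies on one of these. Each $\Delta_y$ is contained in $V'$ or disjoint from it. Let $T\to Y$ be a map from a smooth connected affine curve. As $\calA_{g,1,N}$ is smooth, $T\to\calA$ lifts to a map from a smooth formal curve over $\calO_C$. The generic fiber of this curve is connected and maps to $V_Y$. It meets $\Delta_y$ for every $y$ in the image of $T(k)$. Therefore $\{y:\Delta_y\subset V'\}=Y'(k)$ for a union $Y'$ of connected components of $Y$.

Every rank one point of $\calT$ has a neighborhood in $X_0^\circ$ contained in $\calT$. Hence every nonempty open and closed subset of $V_Y$ has a $C$-point, and so $V'=V_{Y'}$.
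\end{proof}

\subsection{}
We apply this construction in two situations.
\begin{itemize}
\item[(I)] $\calZ=\calA^f$ with $f\le g-2$. We take $r=f$ in Subsection~\ref{sec:41}, and let $\Theta$ be the open subset $S^\circ=\{L: L\cap\Lambda=W\}$ of $S$.
\item[(II)] $\calZ=\calA^{\le f}$. We take $r=0$, and let $\Theta\subset\Fl$ be the set of $L$ for which $L\cap\Lambda$ has rank at most $f$.
\end{itemize}
Let $P\subset G(\Z_p)$ be the stabilizer of $W$, and let $Q$ be the kernel of the surjection $P\to\GL(\Lambda/W^\perp)=\GL_r(\Z_p)$.

In both cases $X[\Theta]\to\calT$ is a $P$-torsor, by \eqref{eq:mult}. In case (I), the $p$-divisible group over $R^\circ$ has a multiplicative part and an \'etale quotient, since its $p$-rank is constant modulo $p$. The torsor consists of the symplectic trivializations of the Tate module that identify $W$ with the multiplicative part. Its quotient by $Q$ is the lift of the Igusa tower.

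\begin{prop}\label{criterion}
In either situation, assume the following.
\begin{itemize}
\item[(A)] $X[\Theta]$ is nonempty and connected, for every level $N$.
\item[(B)] For every cover $Y$ of $\calZ$, the pull-back of $V_Y$ to $X[\Theta]$ is congruence.
\end{itemize}
Then $\calZ$ is connected, and the monodromy $\pi_1(\calZ,\bar x)\to\GL_r(\Z_p)\times K(N)$ is an isomorphism.
\end{prop}

\begin{proof}
A finite continuous $\GL_r(\Z_p)\times K(N)$-set $\Sigma$ defines a cover $Y_\Sigma$ of $\calZ$. If $\Sigma$ is transitive, then $V_{Y_\Sigma}$ is connected by (A), and so is $Y_\Sigma$. This proves connectedness and surjectivity. For injectivity we must show that every cover $Y$ has the form $Y_\Sigma$.

By (A) and (B), $V_Y$ is the cover attached to a finite continuous $P\times K(N)$-set $\Sigma$. By Lemma~\ref{faithful}, it suffices to show that $Q$ acts trivially on $\Sigma$. Let $H$ be the kernel of the action of $P$. It is a normal subgroup.

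Choose a point of $\calZ$ of the form $A_0\times E_0$, with $E_0$ a supersingular elliptic curve. Lift $A_0$ to $\calO_C$, and let $E_0$ vary in its Lubin--Tate disc over $C$. On this disc $V_Y$ and the prime-to-$p$ Tate module are constant. The Tate module of the elliptic curve has monodromy $\SL_2(\Z_p)$, because the geometric components of the Lubin--Tate tower are indexed by the determinant \cite{strauch}. So $H$ contains the group $\SL_2(\Z_p)$ of a hyperbolic plane in $M$. Being normal in $P$, it contains all the transvections
\[ T_v^a:x\mapsto x+a\langle x,v\rangle v\qquad(a\in\Z_p) \]
for which $v\in W\oplus M$ has primitive image in $M$. In particular, $H\supset\Sp(M)$.

The kernel of $Q\to\Sp(M)$ is an extension of $\Hom(M,W)$ by the group of symmetric maps $W'\to W$. For primitive $v\in M$ and $w\in W$, the element $T^1_{v+w}T_v^{-1}$ of $H$ maps to $\langle\,\cdot\,,v\rangle w$. These elements generate $\Hom(M,W)$. The group of symmetric maps is generated by the $T_w^a$ with $w\in W$. These lie in $H$ too, since for $v=e_{g-1}$ and $v'=e_g$ we have
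\[ T_w^a=T^a_{v+w}\,T^a_{v'+w}\,T^a_{v+v'}\,T_v^{-a}\,T_{v'}^{-a}\,T^{-a}_{v+v'+w}. \]
Hence $H\supset Q$.
\end{proof}

\section{Proof of Theorems~\ref{main} and~\ref{closed}}\label{sec:6}

\subsection{Proof of Theorem~\ref{closed}}
In situation (II), the complement of $\Theta$ is empty if $f=g$. Otherwise it is the union of the $G(\Z_p)$-translates of $\{L: e_1,\dots,e_{f+1}\in L\}$. It is thin and contained in $\spe^{-1}(Z_\rat)$. Conditions (A) and (B) follow from Propositions~\ref{hartogs}(ii) and~\ref{purity} with $Z=Z_\rat$. \qed

\subsection{}\label{sec:62}
Consider situation (I). Let $O\subset\Fl$ be the set of $L$ with $L\cap W'=0$. Let $O^+\subset O$ be the set where the reduction of $L$ has this property. It is the union of the charts whose center contains $W$. For $L\in O$, let $q(L)\in S$ be the sum of $W$ and the image of $L\cap(M\oplus W')$ in $M$. Let $t\in G(\Q_p)$ act on $W$, $M$, $W'$ by $p^{-1}$, $1$, $p$ respectively. In the coordinates of Subsection~\ref{sec:41},
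\[ q(z_{11},z_{12},z_{22})=(0,0,z_{22}),\qquad t(z_{11},z_{12},z_{22})=(p^2z_{11},pz_{12},z_{22}). \]
For a quasi-compact open $U\subset S$ and $j\in\Z$, put $U(j)=t^j(O^+\cap q^{-1}(U))$. These quasi-compact opens of $\Fl$ decrease with $j$, and
\begin{equation}\label{eq:contract}
\bigcap_j U(j)=U,\qquad \bigcup_jU(j)=q^{-1}(U).
\end{equation}

For primitive $v\in M$, the Lagrangians meeting $W'+\langle v\rangle$ nontrivially form a subvariety of codimension at least $g-f$. Indeed, the lines of this isotropic space depend on $f$ parameters, and containing a given line is a condition of codimension $g$. The intersection of the subvariety with $S$ is $\{L\in S:v\in L\}$, which has codimension $g-f$ in $S$.

Let $B\subset\Fl$ be the union of these subvarieties over all primitive $v\in M$. Let $Z\subset\Fl_k$ be the corresponding finite union over the nonzero $v\in M/pM$. Then $B$ is thin in $\Fl$, the set $B\cap S$ is thin in $S$, and $B\subset\spe^{-1}(Z)$. Putting $\Omega=\Fl\setminus B$, we have
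\[ S^\circ=S\setminus B,\qquad \Omega=q^{-1}(S^\circ),\qquad \Fl_Z=S_Z(0). \]
By \eqref{eq:contract},
\begin{equation}\label{eq:limit}
X[S_Z]=\varprojlim_j X[t^j\Fl_Z],\qquad\text{and}\qquad t^j:X[\Fl_Z]\xrightarrow{\ \sim\ }X[t^j\Fl_Z].
\end{equation}
Proposition~\ref{purity}(1) shows that $X[S_Z]$ is nonempty and connected. By Proposition~\ref{hartogs}(ii), so is $X[S^\circ]$. This proves (A) for all $f\le g-2$.

Suppose that $f\le g-3$, and let $V$ be any cover of $X[S^\circ]$. By \eqref{eq:limit}, its restriction to $X[S_Z]$ extends to some $X[t^j\Fl_Z]$. The extension is congruence by Proposition~\ref{purity}(2). By Proposition~\ref{hartogs}(ii), applied at the larger level, $V$ is congruence. This proves (B) for $f\le g-3$.

For $f=g-2$, condition (B) is Proposition~\ref{codim2} below. Proposition~\ref{criterion} then gives the ``if'' part of Theorem~\ref{main}.

\subsection{}\label{sec:63}
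We now allow any $g\ge 1$ and prove the ``only if'' part. The group $\GL_f(\Z_p)\times K(N)$ is topologically finitely generated. There are three cases.

If $f\ge g-1$ and $f\ge 1$, then $\calA^f$ is an Ekedahl--Oort stratum of positive dimension, and it is quasi-affine \cite{oort}. So there is a morphism $\calA^f\to\mathbb A^1_k$ that is nonconstant on a curve through the base point. The induced map on fundamental groups has open image. By Artin--Schreier theory $\pi_1(\mathbb A^1_k)$ is not topologically finitely generated, so neither is $\pi_1(\calA^f,\bar x)$.

If $(g,f)=(2,0)$, then $\calA^f$ is a union of rational curves. The normalization of each has $p^2+1$ superspecial points, and $p+1$ branches pass through each superspecial point \cite{ko}. Every component of the incidence graph therefore contains a cycle, and $\pi_1(\calA^f,\bar x)$ has $\widehat\Z$ as a quotient. But $K(N)$ has finite abelianization.

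If $(g,f)=(1,0)$, then $\calA^f$ is finite and its fundamental group is trivial. \qed

\section{The stratum of $p$-rank $g-2$}\label{sec:7}

In this section $g\ge 3$ and $f=g-2$, and we keep the notation of Subsection~\ref{sec:62}. As $Z$ has codimension two, Proposition~\ref{purity}(2) does not apply. We shall first extend the cover to $X[\Omega]$, and then glue its translates to reach a larger domain.

\subsection{}
For an abelian scheme $A$ of constant $p$-rank, let $H_A\subset A[p^2]$ be the preimage of $A[p]^{\rm mul}$ under the map $p:A[p^2]^0\to A[p]^0$ of connected parts. Put $\Phi(A)=A/H_A$. Transport the polarization and the level structure by the quasi-isogeny $A\to\Phi(A)$ which is $p^{-1}$ times the quotient map. This quasi-isogeny induces an isomorphism on the local-local parts of the $p$-divisible groups. We obtain a morphism $\Phi:\calA^f\to\calA^f$.

\begin{lm}\label{frob}
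For every cover $Y$ of $\calA^{g-2}$, there is an $s\ge 1$ with $(\Phi^s)^*Y\simeq Y$.
\end{lm}

\begin{proof}
Let $\calL$ be the reduced moduli scheme of triples $(A_1,\lambda_1,\eta_1)$ of dimension $g$ and $p$-rank $g-2$, where $\ker\lambda_1$ has order $p^2$ and is killed by Frobenius and Verschiebung. Let $\beta:\calP\to\calL$ be the $\mathbb P^1$-bundle of subgroups of order $p$ in $\ker\lambda_1$. Dividing by the subgroup gives a morphism $\nu:\calP\to\calA^{g-2}$. It is proper, because $\calP$ is closed in the scheme of subgroups of order $p$ of the dual of the universal abelian scheme.

The local-local parts of these abelian varieties are $p$-divisible groups of supersingular surfaces. On $\calL$ they are superspecial. The fiber of $\nu$ has $p+1$ points when the local-local part is superspecial, and one point otherwise (\cite{ko}, or the duals of \cite[Lemmas 8.3 and 8.4]{yu}). The construction of $\Phi$ applies to $\calL$ and $\calP$, and it commutes with $\beta$ and $\nu$.

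Choose $s$ such that $p^s\equiv 1\pmod N$ and $Y$ is defined over $\F_{p^{2s}}$. Let $\Fr$ be the $k$-linear endomorphism $A\mapsto A^{(p^{2s})}$ of each of the three moduli schemes. Then $\Fr^*Y\simeq Y$. If the local-local part of $A$ is superspecial, then $H_A$ is the kernel of the square of Frobenius. It follows that $\Phi^s=\Fr$ on $\calL$. It also follows that $\Phi^s(z)=\Fr(z)$ for each $z\in\calP(k)$ such that $\nu(z)$ has superspecial local-local part.

Since $\beta$ is a $\mathbb P^1$-bundle, $\nu^*Y=\beta^*Y_1$ for a cover $Y_1$ of $\calL$. We get an isomorphism
\[ \nu^*(\Phi^s)^*Y=\beta^*(\Phi^s)^*Y_1=\beta^*\Fr^*Y_1=\nu^*\Fr^*Y. \]
Its fiber at $z$ is the identity whenever $\Phi^s(z)=\Fr(z)$. Every other point $z$ is alone in its fiber under $\nu$. So the two pull-backs of the isomorphism to $\calP\times_{\calA^{g-2}}\calP$ agree at all $k$-points, and hence agree. As $\nu$ is proper and surjective, the isomorphism descends \cite[IX.3]{sga1}. Thus $(\Phi^s)^*Y\simeq\Fr^*Y\simeq Y$.
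\end{proof}

\begin{lm}\label{basin}
For every cover $Y$ of $\calA^{g-2}$, the pull-back $V$ of $V_Y$ to $X[S^\circ]$ extends to a cover of $X[\Omega]$.
\end{lm}

\begin{proof}
The element $t^{-1}$ replaces an abelian variety with Tate module $\Lambda$ by the quasi-isogenous one with Tate module $t\Lambda=p^{-1}W\oplus M\oplus pW'$. By \eqref{eq:mult}, on $X[S^\circ]$ this operation reduces to $\Phi$. So $(t^{-1})^*V$ is the pull-back of $V_{\Phi^*Y}$. By Lemma~\ref{frob} there is an isomorphism $\theta:\tau^*V\simeq V$, where $\tau=t^s$.

Let $U\subset S^\circ$ be quasi-compact open. By \eqref{eq:contract}, for large $j$ the pair $(V,\theta)$ extends from $X[U]$ to a pair $(V',\theta')$ on $X[U(j)]$. For $i\ge 0$, the cover $(\tau^i)^*V'$ is defined on $X[U(j-is)]$. By means of $\theta'$, each of these covers extends the preceding one. They glue to a $\tau$-equivariant cover of $X[q^{-1}(U)]$.

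This equivariant extension is unique up to unique isomorphism. Indeed, an equivariant isomorphism on $X[U]$ has a unique germ of extension to the $X[U(j)]$, and this germ spreads uniquely under $\tau$. So the extensions glue as $U$ exhausts $S^\circ$, giving a cover over $q^{-1}(S^\circ)=\Omega$.
\end{proof}

\subsection{}
We next show that small translates of $\Omega$ cover a large set.

\begin{lm}\label{move}
Let $L$ be a point of $\Fl$ with $L\cap\Lambda=0$. For every $m$ there is a $\gamma\in\Gamma_m$ with $\gamma L\in\Omega$.
\end{lm}

\begin{proof}
Regard $L$ as a Lagrangian over an algebraically closed field $F\supset\Q_p$, and consider its conjugates under the abstract group $\Aut(F/\Q_p)$. We claim that some conjugate $\sigma L$ satisfies $\dim(L\cap\sigma L)\le g-2$.

Suppose not. Then any two distinct conjugates meet in dimension $g-1$. As $L$ is not rational, it has a conjugate $L'\ne L$. Put $J=L\cap L'$, so that $J^\perp=L+L'$. A third conjugate $L''$ meets $L$ and $L'$ in hyperplanes of $L''$. If these coincide, they equal $J$. Otherwise they span $L''$, so that $L''\subset J^\perp$. In both cases $J\subset L''$. Thus $J$ is the intersection of all conjugates, and it is defined over $\Q_p$. This contradicts $L\cap\Lambda=0$ and proves the claim.

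Consider the set of $\gamma\in G(F)$ such that
\[ \gamma L\in O,\qquad \gamma\sigma L\in O,\qquad q(\gamma L)\cap q(\gamma\sigma L)=W. \]
It is Zariski open. To see that it is nonempty, recall that $G(F)$ is transitive on pairs of Lagrangians with a given dimension of intersection. We can therefore move $(L,\sigma L)$ to the graphs over $\langle e_1,\dots,e_g\rangle$ of the matrices $0$ and $\mathrm{diag}(0,\dots,0,1,\dots,1)$. The second matrix has rank at least two, so its block $z_{22}$ is invertible, as required.

Since $\Gamma_m$ is Zariski dense in $G$, it contains such a $\gamma$. For this $\gamma$ we have $q(\gamma\sigma L)=\sigma q(\gamma L)$. So every rational vector of $q(\gamma L)$ lies in $W$, which means that $q(\gamma L)\in S^\circ$.
\end{proof}

\begin{prop}\label{codim2}
Every cover of $X[\Omega]$ is congruence. Consequently, condition {\rm (B)} holds for $\calA^{g-2}$.
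\end{prop}

\begin{proof}
Let $V$ be a cover of $X[\Omega]$. Its restriction to $X[\Fl_Z]$ comes from some finite level $m\ge 1$. For $\gamma\in\Gamma_m$, the cover $\gamma^*V$ of $X[\gamma^{-1}\Omega]$ is therefore identified with $V$ on $X[\Fl_Z]$.

A finite union of sets $\gamma^{-1}B$ is thin and contained in $\spe^{-1}(Z)$. By Proposition~\ref{hartogs}(ii), the identifications $\gamma^*V\simeq\gamma'^*V$ extend uniquely to $X[\gamma^{-1}\Omega\cap\gamma'^{-1}\Omega]$. By the same proposition they satisfy the cocycle condition on triple intersections. So $V$ extends to a cover of $X[\Omega^+]$, where $\Omega^+=\bigcup_{\gamma\in\Gamma_m}\gamma^{-1}\Omega$.

Lemma~\ref{move} shows that $\Omega^+$ contains $\Fl_{Z_\rat}$. As $Z_\rat$ has codimension $g\ge 3$, the extended cover is congruence over $\Fl_{Z_\rat}$ by Proposition~\ref{purity}(2). In particular, $V$ is congruence over $\Fl_{Z\cup Z_\rat}$. It is then congruence over $\Omega$ by Proposition~\ref{hartogs}(ii). The last assertion follows from Lemma~\ref{basin}.
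\end{proof}

This finishes the proof of Theorem~\ref{main}.

\section{The strata with Iwahori level structure}\label{sec:8}

We prove Theorem~\ref{iwahori} using the following consequence of proper base change \cite[XII.5]{sga4}.
\begin{itemize}
\item[$(*)$] A proper morphism of noetherian schemes whose geometric fibers are nonempty, connected and simply connected induces an equivalence on the categories of covers.
\end{itemize}

A point of $\calA^f_{\Gamma_0(p)}$ is a point $(A,\lambda,\eta)$ of $\calA^f$ together with an isotropic flag $H_1\subset\dots\subset H_g\subset A[p]$, where $H_i$ has order $p^i$. Its \emph{type} records which of the quotients $H_i/H_{i-1}$ are \'etale, multiplicative or local-local. The type is locally constant \cite[Section 5]{yu}. Let $\calA_\epsilon$ be the reduced open and closed part on which it takes a given value $\epsilon$, assumed nonempty.

Let $\mathcal B\to\calA^f$ be the cover parametrizing complete flags in $A[p]^{\rm et}$. By Theorem~\ref{main}, it is connected with fundamental group $I_f\times K(N)$. The \'etale parts of the $H_i$ and the $H_i^\perp$ form a complete flag, so they define a proper morphism $\calA_\epsilon\to\mathcal B$.

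At a geometric point, this flag and the type determine the \'etale and multiplicative parts of all the $H_i$. Hence the reduced fiber is $F_{g-f}$, where $F_i$ is the variety of isotropic flags $J_1\subset\dots\subset J_i$, of orders $p,\dots,p^i$, in the local-local part of $A[p]$. As in \cite[Subsection 5.3]{yu}, the reduced fibers of $F_i\to F_{i-1}$ are the spaces of $\alpha_p$-subgroups of $J_{i-1}^\perp/J_{i-1}$. These are nonempty projective spaces.

By $(*)$ and induction, $F_{g-f}$ is connected and simply connected. Applying $(*)$ to $\calA_\epsilon\to\mathcal B$, we find that $\calA_\epsilon$ is connected and has fundamental group $I_f\times K(N)$. \qed

\begin{thebibliography}{99}

\bibitem{bms} H. Bass, J. Milnor and J.-P. Serre, Solution of the congruence subgroup problem for $\SL_n$ $(n\ge3)$ and $\Sp_{2n}$ $(n\ge2)$. \emph{Publ. Math. IH\'ES} \textbf{33} (1967).

\bibitem{bhatnagar} T. Bhatnagar, Local monodromy of unit root $F$-isocrystals from Shimura varieties. arXiv:2607.10054.

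\bibitem{bgr} S. Bosch, U. G\"untzer and R. Remmert, \emph{Non-Archimedean analysis}. Springer, 1984.

\bibitem{bl} S. Bosch and W. L\"utkebohmert, Formal and rigid geometry I. \emph{Math. Ann.} \textbf{295} (1993).

\bibitem{cs} A. Caraiani and P. Scholze, On the generic part of the cohomology of compact unitary Shimura varieties. \emph{Ann. of Math.} \textbf{186} (2017).

\bibitem{chai} C.-L. Chai, Monodromy of Hecke-invariant subvarieties. \emph{Pure Appl. Math. Q.} \textbf{1} (2005).

\bibitem{co} C.-L. Chai and F. Oort, Monodromy and irreducibility of leaves. \emph{Ann. of Math.} \textbf{173} (2011).

\bibitem{ekedahl} T. Ekedahl, The action of monodromy on torsion points of Jacobians. \emph{Arithmetic algebraic geometry}, Progr. Math. 89, Birkh\"auser, 1991.

\bibitem{fc} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}. Springer, 1990.

\bibitem{sga1} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}. Lecture Notes in Math. 224.

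\bibitem{sga2} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}. North-Holland, 1968.

\bibitem{sga4} A. Grothendieck, M. Artin and J.-L. Verdier, \emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas (SGA 4), Tome 3}. Lecture Notes in Math. 305.

\bibitem{vhx} P. van Hoften and L. X. Xiao, Monodromy and irreducibility of Igusa varieties. arXiv:2102.09870.

\bibitem{ko} T. Katsura and F. Oort, Families of supersingular abelian surfaces. \emph{Compositio Math.} \textbf{62} (1987).

\bibitem{kiehl} R. Kiehl, Der Endlichkeitssatz f\"ur eigentliche Abbildungen in der nichtarchimedischen Funktionentheorie. \emph{Invent. Math.} \textbf{2} (1967).

\bibitem{ks} A. Kret and S. W. Shin, $H^0$ of Igusa varieties via automorphic forms. \emph{J. \'Ec. polytech. Math.} \textbf{10} (2023).

\bibitem{lau} E. Lau, Tate modules of universal $p$-divisible groups. \emph{Compositio Math.} \textbf{146} (2010).

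\bibitem{lut} W. L\"utkebohmert, On extension of rigid analytic objects. \emph{M\"unster J. Math.} \textbf{15} (2022).

\bibitem{mantovan} E. Mantovan, On the cohomology of certain PEL-type Shimura varieties. \emph{Duke Math. J.} \textbf{129} (2005).

\bibitem{oort} F. Oort, A stratification of a moduli space of abelian varieties. \emph{Moduli of abelian varieties}, Progr. Math. 195, Birkh\"auser, 2001.

\bibitem{ps} V. Pilloni and B. Stroh, Cohomologie coh\'erente et repr\'esentations galoisiennes. \emph{Ann. Math. Qu\'ebec} \textbf{40} (2016).

\bibitem{torsion} P. Scholze, On torsion in the cohomology of locally symmetric varieties. \emph{Ann. of Math.} \textbf{182} (2015).

\bibitem{diamonds} P. Scholze, \'Etale cohomology of diamonds. arXiv:1709.07343.

\bibitem{strauch} M. Strauch, Geometrically connected components of Lubin--Tate deformation spaces with level structures. \emph{Pure Appl. Math. Q.} \textbf{4} (2008).

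\bibitem{yu} C.-F. Yu, Irreducibility and $p$-adic monodromies on the Siegel moduli spaces. \emph{Adv. Math.} \textbf{218} (2008); arXiv:math/0612839.

\bibitem{zavyalov} B. Zavyalov, \emph{Almost coherent modules and almost coherent sheaves}. Memoirs of the European Mathematical Society, EMS Press.

\end{thebibliography}

\end{document}
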